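\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\inv}{\mathrm{inv}}

\begin{document}

\title{Spectral gap for two-dimensional Yang--Mills dynamics by martingale method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents{}

\begin{abstract}
We prove that the Langevin dynamics of the Yang--Mills measure on the plane,
with compact semisimple structure group, has a spectral gap which is bounded
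below uniformly in the volume, the lattice spacing and the coupling constant.
A Poincar\'e inequality for the continuum measure follows. The proof rests on
a strict submartingale property of the squared gradient.
\end{abstract}

\section{Introduction}

This paper concerns the speed of convergence to equilibrium for the equation
\begin{equation}
\frac{\partial A}{\partial\tau}=-d_{A}^{*}\Omega_{A}+\sqrt{2}\,\sigma\,\eta.\label{eq:SYM}
\end{equation}
Here $A$ is a one-form on $\mathbb{R}^{2}$ with values in the Lie algebra
$\mathfrak{g}$ of a compact connected Lie group $G$, $\Omega_{A}$ is its
curvature, $\sigma>0$ is the coupling constant, and $\eta$ is a space-time
white noise. The group is non-trivial and carries a bi-invariant metric.
Equation (\ref{eq:SYM}) was proposed by Parisi and Wu \cite{PW}. Formally it is
reversible for the Yang--Mills measure
$\exp(-\frac{1}{2\sigma^{2}}\int|\Omega_{A}|^{2})\,dA$.

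Two classes of groups have to be distinguished. If $G$ is abelian, the
curvature solves a linear heat equation with conservative noise. In a box of
side $L$ it needs a time of order $L^{2}$ to relax, and on the plane there is
no spectral gap. If $G$ is semisimple, the linearization of (\ref{eq:SYM}) at
$A=0$ is the same massless equation, and gauge invariance forbids adding a
mass term. A gap, if there is one, has to be produced by the nonlinearity.
That the geometry of the space of non-abelian connections modulo gauge
transformations should produce spectral gaps is an idea of Singer \cite{Si}
and Feynman \cite{Fe}, put forward for the quantum Yang--Mills Hamiltonian.

To make the question precise we pass to the lattice. By a \emph{weight} we
mean a smooth, strictly positive probability density $\rho$ on $G$, with
respect to normalized Haar measure, such that
$\rho(hgh^{-1})=\rho(g)=\rho(g^{-1})$. Orient the edges of $\mathbb{Z}^{2}$
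rightwards and upwards, and attach a variable $U_{e}\in G$ to each of them.
The holonomy $U_{\gamma}$ of a path $\gamma$ is the ordered product of the
$U_{e}^{\pm1}$ along it. For a rectangle $\Lambda\subset\mathbb{Z}^{2}$ set
\begin{equation}
\mu_{\Lambda}(dU)=\prod_{p\subset\Lambda}\rho(U_{\partial p})\prod_{e\subset\Lambda}dU_{e},\label{eq:mu}
\end{equation}
where $p$ runs over the plaquettes, that is, the unit squares. Integrating out
the edges of one side of $\Lambda$ removes one row or column of plaquettes. So
the $\mu_{\Lambda}$ are probability measures, and they are the marginals of one
measure $\mu$ on the whole lattice. It is preserved by the gauge
transformations $U_{xy}\mapsto k_{x}U_{xy}k_{y}^{-1}$, $k_{x}\in G$. The
lattice Langevin dynamics is the diffusion with Dirichlet form
\[
\cE(F)=\sum_{e}\int|\nabla_{e}F|^{2}\,d\mu .
\]
Its spectral gaps in $\Lambda$ and in infinite volume are
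\[
\lambda(\Lambda)=\inf_{F}\frac{\cE(F)}{\Var_{\mu}(F)},\qquad
\lambda=\inf_{\Lambda}\lambda(\Lambda),
\]
where $F$ ranges over the non-constant smooth functions of the edges of
$\Lambda$. Restricting to gauge invariant $F$ defines
$\lambda^{\inv}(\Lambda)$ and $\lambda^{\inv}\geq\lambda$.

Two weights are in common use. The first is the heat kernel $p_{t}$ of
$\frac{1}{2}\Delta$ on $G$, which goes back to Migdal \cite{Mi}. The continuum
Yang--Mills measure on the plane was constructed by Gross, King and Sengupta
\cite{GKS} and by Driver \cite{Dr}. Its restriction to
$\varepsilon\mathbb{Z}^{2}$ is, modulo gauge transformations, exactly $\mu$
with
\[
\rho=p_{t},\qquad t=\sigma^{2}\varepsilon^{2}.
\]
The second is Wilson's weight on $SU(N)$,
\begin{equation}
\rho_{\beta}(g)=c_{\beta}\exp\left(\beta\operatorname{Re}\tr g\right),\qquad\beta\geq0,\label{eq:wilson}
\end{equation}
for which $\beta$ plays the part of $1/t$. On $SU(N)$ we always use the
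Hilbert--Schmidt metric. If one writes $U_{e}=\exp(\varepsilon A_{e})$, the
product metric $\sum_{e}\varepsilon^{2}|\delta A_{e}|^{2}$ is a Riemann sum
for $\int|\delta A|^{2}$. Hence (\ref{eq:SYM}) corresponds to the form
$\sigma^{2}\cE$, with no power of $\varepsilon$ in front. The problem is
therefore whether $\lambda$ stays away from zero as $t\rightarrow0$, or as
$\beta\rightarrow\infty$.

Let us review what is known. Chandra, Chevyrev, Hairer and Shen \cite{CCHS}
gave a meaning to (\ref{eq:SYM}) on the two-dimensional torus, as a Markov
process on gauge orbits. Chevyrev and Shen \cite{CS} then proved that it is the
limit of the lattice dynamics and that it leaves the Yang--Mills measure
invariant. As for spectral gaps, the closest result is due to Shen, Zhu and Zhu
\cite{SZZ}. By the criterion of Bakry and \'Emery \cite{BE}, they obtained
Poincar\'e and logarithmic Sobolev inequalities in infinite volume and in every
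dimension, at strong coupling. In dimension two and for the weight
(\ref{eq:wilson}), their bound reads
\begin{equation}
\lambda\geq\frac{N}{2}-8\beta,\qquad0\leq\beta<\frac{N}{16}.\label{eq:SZZ}
\end{equation}
The term $N/2$ is the Ricci curvature of $SU(N)$, and the term $8\beta$ bounds
the Hessian of the action. That Hessian does have negative eigenvalues of order
$\beta$, so the criterion cannot reach the continuum limit. One can also use
the independence of the plaquettes in an axial gauge. In a square $\Lambda_{L}$
of side $L$ this easily gives
\begin{equation}
\lambda^{\inv}(\Lambda_{L})\geq\frac{1}{tL^{2}}\label{eq:easy}
\end{equation}
for $\rho=p_{t}$, which is the abelian rate and vanishes in infinite volume.
For scalar fields, inequalities uniform in both the volume and the lattice
spacing were proved by Bauerschmidt and Bodineau \cite{BB} for the massive
sine-Gordon model, and by Bauerschmidt and Dagallier \cite{BD} for
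$\varphi_{2}^{4}$ and $\varphi_{3}^{4}$, in suitable ranges of the parameters.
We are not aware of such a result for a non-abelian gauge field.

In this paper, $\lambda_{G}$ denotes the first positive eigenvalue of $-\Delta$
on $G$, and $K$ the least eigenvalue of the Ricci tensor of $G$. Thus $K>0$ if
and only if $G$ is semisimple. For a weight $\rho$, let $C_{\rho}$ be the best
constant in the inequality
$\Var_{\rho}(f)\leq C_{\rho}\int_{G}|\nabla f|^{2}\rho\,dg$, and set
\[
\Pi=\int_{G}\Ad(g)\rho(g)\,dg .
\]
If $|\Pi v|=|v|$, then $\Ad(g)v$ does not depend on $g$, so $v$ is central.
Hence the operator norm $\|\Pi\|$ is less than one when $G$ is semisimple. Our
results are the following.

\begin{thm}
\label{thm:main}Let $G$ be semisimple, let $\rho$ be a weight, and let $\ell$ be
the least positive integer with $\|\Pi\|^{\ell^{2}}\leq\frac{1}{3}$. Then every
smooth function $F$ of finitely many edges satisfies
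\begin{equation}
\Var_{\mu}(F)\leq\max\left\{ 45\,\ell^{2}C_{\rho},\ \frac{8}{\lambda_{G}}\right\} \cE(F).\label{eq:main}
\end{equation}
\end{thm}

Both $\ell$ and $C_{\rho}$ are computed from a single plaquette. As the lattice
is refined, $\ell^{2}$ grows at the same rate as $C_{\rho}$ decays. This answers
the question raised above.

\begin{cor}
\label{cor:heat}If $G$ is semisimple and $\rho=p_{t}$, then for every $t>0$
\[
\frac{K}{100}\leq\lambda\leq\lambda_{G}.
\]
In particular, $N/200\leq\lambda<N$ for $G=SU(N)$.
\end{cor}

At infinite coupling $\mu$ is a product of Haar measures, and $\lambda\geq K$
by Lichnerowicz's theorem. The corollary says that this bound persists at every
coupling, up to a numerical factor which does not even depend on the group. In
the time scale of (\ref{eq:SYM}), the lattice dynamics converges in $L^{2}$ at
a rate at least $\sigma^{2}K/100$, whatever the volume and the spacing.

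The inequality passes to the continuum. Let $\gamma$ be a loop in a dyadic
lattice $2^{-k}\mathbb{Z}^{2}$, parametrized by arc length. Let $\chi$ be a
smooth real central function on $G$, and let $\varphi\in C_{c}(\mathbb{R}^{2})$.
The associated smeared Wilson loop and its $L^{2}$ gradient with respect to $A$
are
\begin{equation}
W=\int\varphi(x)\chi(U_{x+\gamma})\,dx,\qquad
\frac{\delta W}{\delta A}(y)=\int\varphi(y-\gamma_{s})\,\nabla\chi(U_{y,s})\otimes\dot{\gamma}_{s}\,ds.\label{eq:smeared}
\end{equation}
Here $U_{y,s}$ is the holonomy of the loop $y-\gamma_{s}+\gamma$ started at time
$s$, when it is at the point $y$. The gradient of a smooth function of several
such $W$ is defined by the chain rule.

\begin{cor}
\label{cor:cont}Let $G$ be semisimple and $\sigma>0$. Under the Yang--Mills
measure on $\mathbb{R}^{2}$, every smooth function $F$ of finitely many smeared
Wilson loops satisfies
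\[
\Var(F)\leq\frac{100}{K}\,E\int_{\mathbb{R}^{2}}\left|\frac{\delta F}{\delta A}(y)\right|^{2}dy .
\]
\end{cor}

For Wilson's weight the answer depends on $N$.

\begin{cor}
\label{cor:wilson}Let $G=SU(N)$ and $\rho=\rho_{\beta}$. If $N=2$ or $N=3$,
there is $c>0$ such that $\lambda\geq c$ for all $\beta\geq0$. If $N\geq5$,
there are $c,C>0$ such that $\lambda^{\inv}\leq Ce^{-c\beta}$ for all large
$\beta$.
\end{cor}

So for $SU(2)$ and $SU(3)$ the restriction on $\beta$ in (\ref{eq:SZZ})
disappears altogether. The slowing down for $N\geq5$ is a lattice effect. It is
caused by local maxima of $\operatorname{Re}\tr g$ at central elements, which
are familiar in the physics literature \cite{BaD}. Our last result shows that
the order of the gap is exact for gauge invariant functions as well, and that
semisimplicity is necessary.

\begin{thm}
\label{thm:sharp}Let $\rho=p_{t}$ with $0<t\leq1$. If $G$ is semisimple, then
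for every $L\geq4$
\[
c\left(1+\frac{1}{tL^{2}}\right)\leq\lambda^{\inv}(\Lambda_{L})\leq C\left(1+\frac{1}{tL^{2}}\right).
\]
If $G$ is not semisimple, then $\lambda^{\inv}\leq Ct$. The constants $c,C>0$
depend only on $G$ and its metric. Consequently $\inf_{t>0}\lambda>0$ if and
only if $G$ is semisimple.
\end{thm}

These statements concern the Langevin generator on the plane and on rectangles
with free boundary conditions. We do not treat closed surfaces, logarithmic
Sobolev inequalities, or Wilson's weight on $SU(4)$, and we make no claim about
the relativistic Yang--Mills Hamiltonian.

The method is taken from the work of Hu, Qian and Zhang \cite{HQZ} on the porous
medium equation. They run a solution and its squared gradient $H$ along a
stochastic process and play two decompositions against each other. One
identifies the time integral of $H$, and the other shows that $H$ is a
submartingale. Martingale proofs of Poincar\'e inequalities have a long history
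of their own; see Lu and Yau \cite{LY} for spin systems, and Fang \cite{Fa} and
Capitaine, Hsu and Ledoux \cite{CHL} for path spaces. What we add is that gauge
invariance supplies a further identity, transversal to the time direction. It
forces $H$ to grow by a fixed factor whenever the process sweeps out a square of
side $\ell$.

Section 2 presents the method for the heat equation on $G$, which is the case
of one plaquette. Section 3 contains the proofs of the results above.

\section{Variance estimate for the heat equation}

We identify tangent vectors of $G$ with elements of $\mathfrak{g}$ through
\[
\langle\nabla f(g),v\rangle=\frac{d}{ds}\Big|_{s=0}f(e^{sv}g).
\]
Since $ge^{sv}=e^{s\Ad(g)v}g$ and $\Ad(g)$ is orthogonal, we also have
\begin{equation}
\frac{d}{ds}\Big|_{s=0}f(ge^{sv})=\langle\Ad(g)^{-1}\nabla f(g),v\rangle.\label{eq:right}
\end{equation}

Let $u$ solve $\partial_{s}u=\frac{1}{2}\Delta u$ on $G$ with smooth initial
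value $f$, and let $\xi$ be Brownian motion on $G$ started at the identity. Fix
$t>0$ and consider, for $0\leq s\leq t$,
\[
Y_{s}=u(t-s,\xi_{s}),\qquad H_{s}=|\nabla u|^{2}(t-s,\xi_{s}).
\]
By It\^o's formula, $Y$ is a martingale with quadratic variation $\int H\,ds$.
Therefore
\begin{equation}
\Var_{p_{t}}(f)=E\int_{0}^{t}H_{s}\,ds.\label{eq:heatY}
\end{equation}
By It\^o's and Bochner's formulas, the finite variation part of $H$ is
\[
\left(|\nabla^{2}u|^{2}+\Ric(\nabla u,\nabla u)\right)ds\geq KH_{s}\,ds .
\]
All derivatives of $u$ are bounded, so $e^{-Ks}H_{s}$ is a submartingale. This
gives $E[H_{s}]\leq e^{-K(t-s)}E[H_{t}]$, which we insert in (\ref{eq:heatY}).

The operator $\Pi$ is governed by the same curvature. If $(v_{a})$ is an
orthonormal basis of $\mathfrak{g}$, then
$\Ric=-\frac{1}{4}\sum_{a}\ad(v_{a})^{2}$. Hence $\Delta\Ad=-4\Ric\circ\Ad$, and
$E[\Ad(\xi_{t})]=\exp(-2t\Ric)$. We have obtained the following classical facts;
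see \cite{BE} for the first.

\begin{thm}
\label{thm:one}For $\rho=p_{t}$,
\[
C_{\rho}\leq\int_{0}^{t}e^{-Ks}\,ds\leq\min\left\{ t,\frac{1}{K}\right\} ,\qquad\|\Pi\|=e^{-2Kt}.
\]
\end{thm}

\noindent\textbf{Remark.} In the next section each column of plaquettes becomes
a Brownian motion on $G$, observed at multiples of $t$. Applied column by
column, the argument above makes $H$ double in about $1/(Kt)$ rows. This leads
to a gap of order $K^{2}t$, which is lost in the continuum limit. We need $H$ to
double in about $1/\sqrt{Kt}$ rows, and this gain has to come from a relation
between different columns.

\section{Variance estimate for the Yang--Mills measure}

\subsection{Gauge invariant functions}

In this subsection $F$ is a smooth gauge invariant function of the edges of
$\Lambda=\{0,\dots,m\}\times\{0,\dots,n\}$. We regard it as a function of all
the edges of $\mathbb{Z}^{2}$, so that $\nabla_{e}F=0$ for
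$e\not\subset\Lambda$. The horizontal edge from $(i-1,j)$ to $(i,j)$ is denoted
by $\mathsf{h}(i,j)$, and the vertical edge from $(i,j-1)$ to $(i,j)$ by
$\mathsf{v}(i,j)$.

\subsubsection{From gauge field to random walks}

Let $\xi_{i,j}$, $i\in\mathbb{Z}$, $j\geq1$, be independent with density $\rho$,
and set
\[
X_{i,0}=1,\qquad X_{i,j}=\xi_{i,j}X_{i,j-1}.
\]
The row index $j$ is our time variable. Write $X_{j}=(X_{i,j})_{i\in\mathbb{Z}}$,
let $\mathcal{F}_{j}$ be generated by $X_{1},\dots,X_{j}$, and let $E_{j}$ be the
conditional expectation given $\mathcal{F}_{j}$. Let $\mathbf{X}$ be the
configuration which equals $X_{i,j}$ on $\mathsf{h}(i,j)$ for $j\geq1$, and $1$
on all other edges. The next lemma is the usual axial gauge; see \cite{Dr}.

\begin{lem}
\label{lem:gauge}For every bounded measurable gauge invariant function $\Phi$ of
the edges of $\Lambda$, we have $\int\Phi\,d\mu=E[\Phi(\mathbf{X})]$.
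\end{lem}

\begin{proof}
The vertical edges and the bottom row form a spanning tree of $\Lambda$. Fix the
variables on this tree. There is a gauge transformation, depending only on them,
which turns them all into $1$. It acts on each remaining variable by a left and
a right translation, so it preserves Haar measure. It also preserves $\Phi$ and
the density in (\ref{eq:mu}). We may therefore set the tree variables equal to
$1$ in the integral. If $x_{i,j}$ is the variable on $\mathsf{h}(i,j)$, the
density becomes $\prod_{i,j}\rho(x_{i,j}x_{i,j-1}^{-1})$, which is the joint
density of the $X_{i,j}$.
\end{proof}

For an array $V=(V_{i,j})_{i\in\mathbb{Z},\,j\geq1}$ of $\mathfrak{g}$-valued
random variables, define
\[
\|V\|^{2}=\sum_{i\in\mathbb{Z}}\sum_{j\geq1}E|V_{i,j}|^{2}.
\]
This norm does not increase if the entries are replaced by conditional
expectations. Nor does it increase if $V_{i,j}$ is replaced by $V_{i+r,j+k}$,
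where $r\in\mathbb{Z}$ and $k\geq0$ are fixed. Put
\[
P_{i,j}=(\nabla_{\mathsf{h}(i,j)}F)(\mathbf{X}),\qquad Q_{i,j}=(\nabla_{\mathsf{v}(i,j)}F)(\mathbf{X}).
\]
Gauge transformations act isometrically on each edge variable, so
$|\nabla_{e}F|^{2}$ is gauge invariant. By Lemma \ref{lem:gauge},
\begin{equation}
\|P\|^{2}+\|Q\|^{2}\leq\cE(F).\label{eq:PQ}
\end{equation}

\subsubsection{Fundamental decompositions}

Let $u_{j}(x_{1},\dots,x_{j})$ be the expectation of $F(\mathbf{X})$ when the
first $j$ rows are set equal to $x_{1},\dots,x_{j}$ and the walks are continued
from $x_{j}$. This is a smooth function of finitely many variables, and it takes
the place of the solution $u$ of Section 2. Define
\[
Y_{j}=u_{j}(X_{1},\dots,X_{j})=E_{j}[F(\mathbf{X})],\qquad
Z_{i,j}=(\nabla_{x_{i,j}}u_{j})(X_{1},\dots,X_{j}),
\]
and $H_{j}=\sum_{i}|Z_{i,j}|^{2}$. The variable $Z_{i,j}$ is bounded and
$\mathcal{F}_{j}$-measurable, and it vanishes unless $1\leq i\leq m$ and
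$j\leq n$. In particular $\|Z\|<\infty$. The first decomposition is the
counterpart of (\ref{eq:heatY}).

\begin{lem}
\label{lem:var}We have
\begin{equation}
\Var_{\mu}(F)\leq C_{\rho}\sum_{j\geq1}E[H_{j}]=C_{\rho}\|Z\|^{2}.\label{eq:var}
\end{equation}
\end{lem}

\begin{proof}
The martingale $Y$ goes from the constant $Y_{0}$ to $Y_{n}=F(\mathbf{X})$. By
Lemma \ref{lem:gauge},
$\Var_{\mu}(F)=\sum_{j}E[\Var(Y_{j}\,|\,\mathcal{F}_{j-1})]$. Given
$\mathcal{F}_{j-1}$, the variable $Y_{j}$ is a smooth function of the
independent variables $\xi_{1,j},\dots,\xi_{m,j}$. Its gradient in $\xi_{i,j}$
is $Z_{i,j}$, because $X_{i,j}=\xi_{i,j}X_{i,j-1}$. The Poincar\'e inequality
tensorizes with the same constant, so
$\Var(Y_{j}\,|\,\mathcal{F}_{j-1})\leq C_{\rho}E_{j-1}[H_{j}]$.
\end{proof}

Next we describe how $Z$ varies along a column and along a row.

\begin{lem}
\label{lem:Z}For all $i\in\mathbb{Z}$ and $j\geq1$,
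\begin{align}
Z_{i,j} & =E_{j}\Big[\sum_{k\geq j}P_{i,k}\Big],\label{eq:vert}\\
Z_{i,j} & =\Ad(X_{i,j})\left(Z_{i+1,j}-E_{j}[Q_{i,j}]\right).\label{eq:hor}
\end{align}
\end{lem}

\begin{proof}
The transition density $\rho(yx^{-1})$ is unchanged under
$(x,y)\mapsto(xh,yh)$. As $\rho$ is central, it is also unchanged under
$(x,y)\mapsto(hx,hy)$. Consequently, if $(X_{i,k})_{k\geq j}$ is the walk
started from $x$, then $(hX_{i,k})_{k\geq j}$ and $(X_{i,k}h)_{k\geq j}$ have the
laws of the walks started from $hx$ and $xh$. Use these two representations in
the definition of $u_{j}$, with $h=e^{sv}$ and the other columns unchanged, and
differentiate at $s=0$. The first one gives (\ref{eq:vert}). By
(\ref{eq:right}), the second one gives
\begin{equation}
\Ad(X_{i,j})^{-1}Z_{i,j}=E_{j}\Big[\sum_{k\geq j}\Ad(X_{i,k})^{-1}P_{i,k}\Big].\label{eq:vertR}
\end{equation}

Now apply the gauge transformation which equals $e^{sv}$ at the vertex $(i,k)$,
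$k\geq1$, and $1$ elsewhere. It multiplies the variables on $\mathsf{h}(i+1,k)$
and $\mathsf{v}(i,k+1)$ on the left by $e^{sv}$, and those on $\mathsf{h}(i,k)$
and $\mathsf{v}(i,k)$ on the right by $e^{-sv}$. The function $F$ does not
change, and $\mathbf{X}$ equals $1$ on vertical edges. Hence
\[
P_{i+1,k}-\Ad(X_{i,k})^{-1}P_{i,k}=Q_{i,k}-Q_{i,k+1}.
\]
Sum over $k\geq j$ and apply $E_{j}$. The right hand side telescopes, and by
(\ref{eq:vert}) and (\ref{eq:vertR}) we get
$Z_{i+1,j}-\Ad(X_{i,j})^{-1}Z_{i,j}=E_{j}[Q_{i,j}]$. This is (\ref{eq:hor}).
\end{proof}

Up to errors controlled by $\cE(F)$, identity (\ref{eq:vert}) says that $Z$ is a
martingale along each column, so that $H$ is a submartingale. Identity
(\ref{eq:hor}) is a form of Gauss's law, and says that $Z$ is parallel along
each row. The parallel transport along a row is refreshed by the noise as time
goes on. In order to remain parallel, $Z$ must therefore fluctuate.

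\subsubsection{Bound for the gradient process $Z$}

Fix an integer $\ell\geq1$. We split $Z_{i,j+\ell}$ into its prediction at time
$j$ and the remaining fluctuation:
\[
S_{i,j}=E_{j}[Z_{i,j+\ell}],\qquad M_{i,j}=Z_{i,j+\ell}-S_{i,j}.
\]
The submartingale property bounds the total fluctuation from above.

\begin{lem}
\label{lem:upper}We have
\begin{equation}
\|M\|^{2}\leq\|Z\|^{2}-\|S\|^{2},\qquad0\leq\|Z\|-\|S\|\leq\ell\|P\|.\label{eq:upper}
\end{equation}
\end{lem}

\begin{proof}
By orthogonality, $E|S_{i,j}|^{2}+E|M_{i,j}|^{2}=E|Z_{i,j+\ell}|^{2}$. Summing
over $i$ and $j$ gives the first inequality, and with it $\|S\|\leq\|Z\|$. By
(\ref{eq:vert}),
\[
Z_{i,j}-S_{i,j}=\sum_{k=0}^{\ell-1}E_{j}[P_{i,j+k}],
\]
so that $\|Z-S\|\leq\ell\|P\|$.
\end{proof}

Gauss's law bounds the same quantity from below.

\begin{lem}
\label{lem:lower}We have
\begin{equation}
\left(1-\|\Pi\|^{\ell^{2}}\right)\|S\|\leq\|M\|+\ell\|Q\|.\label{eq:lower}
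\end{equation}
\end{lem}

\begin{proof}
Introduce the orthogonal transformations
\[
R_{i,j}=\Ad(X_{i,j})\Ad(X_{i+1,j})\cdots\Ad(X_{i+\ell-1,j}).
\]
Applying (\ref{eq:hor}) $\ell$ times, we find
\[
Z_{i,j}=R_{i,j}Z_{i+\ell,j}+D_{i,j},\qquad|D_{i,j}|\leq\sum_{r=0}^{\ell-1}\left|E_{j}[Q_{i+r,j}]\right|,
\]
whence $\|D\|\leq\ell\|Q\|$. Write this identity in row $j+\ell$, substitute
$Z_{i+\ell,j+\ell}=S_{i+\ell,j}+M_{i+\ell,j}$, and apply $E_{j}$. Since
$S_{i+\ell,j}$ is $\mathcal{F}_{j}$-measurable,
\begin{equation}
S_{i,j}=E_{j}[R_{i,j+\ell}]\,S_{i+\ell,j}+E_{j}[R_{i,j+\ell}M_{i+\ell,j}]+E_{j}[D_{i,j+\ell}].\label{eq:square}
\end{equation}
The $\ell$ factors of $R_{i,j+\ell}$ belong to different columns, so they are
independent given $\mathcal{F}_{j}$. Each of them satisfies
\[
E_{j}[\Ad(X_{i+r,j+\ell})]=\Pi^{\ell}\Ad(X_{i+r,j}).
\]
Thus $E_{j}[R_{i,j+\ell}]$ is a product of $\ell$ operators of norm at most
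$\|\Pi\|^{\ell}$. Taking the norm of the arrays in (\ref{eq:square}) yields
\[
\|S\|\leq\|\Pi\|^{\ell^{2}}\|S\|+\|M\|+\ell\|Q\|.\qedhere
\]
\end{proof}

The two bounds are compatible only if $Z$ is small.

\begin{prop}
\label{prop:inv}If $\|\Pi\|^{\ell^{2}}\leq\frac{1}{3}$, then every smooth gauge
invariant function $F$ of finitely many edges satisfies
\[
\Var_{\mu}(F)\leq45\,\ell^{2}C_{\rho}\,\cE(F).
\]
\end{prop}

\begin{proof}
After a translation, $F$ is as above. Put $s=\|S\|$ and $d=\|Z\|-\|S\|$. By
(\ref{eq:upper}),
\[
\|M\|\leq\sqrt{(2s+d)d}\leq\frac{2s+d}{6}+\frac{3d}{2}=\frac{s}{3}+\frac{5d}{3}.
\]
By (\ref{eq:lower}), $\frac{2}{3}s\leq\|M\|+\ell\|Q\|$. It follows that
$s\leq5d+3\ell\|Q\|$. Since $d\leq\ell\|P\|$,
\[
\|Z\|=s+d\leq6\ell\|P\|+3\ell\|Q\|.
\]
The Cauchy--Schwarz inequality and (\ref{eq:PQ}) give
$\|Z\|^{2}\leq45\,\ell^{2}\cE(F)$, and we conclude by (\ref{eq:var}).
\end{proof}

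\subsection{Uniform spectral gap}

\subsubsection{From invariant functions to all functions}

Let $F$ be any smooth function of the edges of $\Lambda$. Denote by $U^{k}$ the
image of $U$ under the gauge transformation $k\in G^{\Lambda}$, and write
\[
F=\bar{F}+F^{\perp},\qquad\bar{F}(U)=\int_{G^{\Lambda}}F(U^{k})\,dk .
\]
The covariance and the bilinear form associated with $\cE$ are gauge invariant.
Moreover $\bar{F}$ is invariant and $F^{\perp}$ has gauge average zero. So the
cross terms vanish, and
\begin{equation}
\Var_{\mu}(F)=\Var_{\mu}(\bar{F})+\int(F^{\perp})^{2}d\mu,\qquad\cE(F)=\cE(\bar{F})+\cE(F^{\perp}).\label{eq:split}
\end{equation}
For fixed $U$, apply the Poincar\'e inequality of Haar measure on $G^{\Lambda}$
to the function $k\mapsto F^{\perp}(U^{k})$, which has mean zero. A vertex $x$
lies on at most four edges, so the squared gradient in $k_{x}$ is at most
$4\sum_{e\ni x}|\nabla_{e}F^{\perp}|^{2}(U^{k})$. Each edge has two ends.
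Summing over $x$ and integrating in $U$, we obtain
\[
\int(F^{\perp})^{2}d\mu\leq\frac{8}{\lambda_{G}}\,\cE(F^{\perp}).
\]
Together with (\ref{eq:split}) and Proposition \ref{prop:inv}, this proves
Theorem \ref{thm:main}.

Now take $\rho=p_{t}$ and use Theorem \ref{thm:one}. If $2Kt\geq\log3$, then
$\ell=1$ and $C_{\rho}\leq1/K$. Otherwise
\[
\ell=\left\lceil \sqrt{\frac{\log3}{2Kt}}\,\right\rceil \leq2\sqrt{\frac{\log3}{2Kt}},\qquad C_{\rho}\leq t .
\]
In both cases $45\,\ell^{2}C_{\rho}\leq90\log3/K<100/K$. Also
$\lambda_{G}\geq K$ by Lichnerowicz's theorem. Hence $\lambda\geq K/100$. By
gauge invariance a single variable $U_{e}$ is Haar distributed, so testing with
a first eigenfunction of $\Delta$ gives $\lambda\leq\lambda_{G}$. On $SU(N)$ we
have $K=N/2$, and
\begin{equation}
\Delta w=-\frac{N^{2}-1}{N}\,w\qquad\text{for }w(g)=\operatorname{Re}\tr g,\label{eq:w}
\end{equation}
so that $\lambda_{G}<N$. This proves Corollary \ref{cor:heat}.

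\subsubsection{From lattice to continuum}

We use the Yang--Mills measure in the axial gauge, as constructed in
\cite{GKS,Dr}. It assigns holonomies, multiplicatively, to polygonal paths whose
sides are parallel to the axes, and it has the following two properties. First,
the holonomy is continuous in probability as a function of the vertices of the
path. Second, gauge invariant functions of the holonomies of the edges of
$\varepsilon\mathbb{Z}^{2}$ have the law given by $\mu$ with
$\rho=p_{\sigma^{2}\varepsilon^{2}}$.

Let $W$ be as in (\ref{eq:smeared}). For small dyadic $\varepsilon$, the sum
\[
W^{\varepsilon}=\varepsilon^{2}\sum_{x\in\varepsilon\mathbb{Z}^{2}}\varphi(x)\chi(U_{x+\gamma})
\]
is a smooth gauge invariant function of finitely many edges of
$\varepsilon\mathbb{Z}^{2}$. Let $e$ be an edge with initial point $y$. Since
$\chi$ is central,
\[
\varepsilon^{-1}\nabla_{e}W^{\varepsilon}=\varepsilon\sum\pm\,\varphi(y-\gamma_{s})\,\nabla\chi(U_{y,s}).
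\]
The sum is over the steps of $\gamma$ in $\varepsilon\mathbb{Z}^{2}$ which are
parallel to $e$. The sign is the orientation of the step, and $s$ is the time at
which the step is at its left or lower end. The right hand side is a Riemann sum
for the component of $\frac{\delta W}{\delta A}(y)$ in the direction of $e$.

All the integrands are bounded, compactly supported and continuous in
probability along each side of $\gamma$. So these Riemann sums converge in
$L^{2}$, uniformly in $y$, and $W^{\varepsilon}\rightarrow W$ boundedly in
probability. If $F^{\varepsilon}$ is obtained from $F$ by replacing each $W$
with $W^{\varepsilon}$, it follows that
$\Var(F^{\varepsilon})\rightarrow\Var(F)$ and
\[
\cE(F^{\varepsilon})=\varepsilon^{2}\sum_{e}E\left|\varepsilon^{-1}\nabla_{e}F^{\varepsilon}\right|^{2}\longrightarrow E\int\left|\frac{\delta F}{\delta A}(y)\right|^{2}dy .
\]
Corollary \ref{cor:cont} now follows from Corollary \ref{cor:heat}.

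\subsubsection{Wilson's weight}

We need a substitute for Theorem \ref{thm:one}. Low temperature estimates of
this kind are well known, see \cite{MS} and, on manifolds, \cite{Ca}. We include
a proof for the case at hand.

\begin{lem}
\label{lem:wilson}Let $N\in\{2,3\}$ and $\rho=\rho_{\beta}$. There are $c,C>0$
such that $\|\Pi\|\leq1-c/\beta$ and $C_{\rho}\leq C/\beta$ for all large
$\beta$.
\end{lem}

\begin{proof}
The operator $\Pi$ is symmetric and commutes with the adjoint representation,
which is irreducible. So it is the scalar
\[
\pi_{\beta}=\int\frac{|\tr g|^{2}-1}{N^{2}-1}\,\rho_{\beta}(g)\,dg .
\]
The function $w$ of (\ref{eq:w}) attains its maximum only at the identity, and
\[
w(e^{v})=N-\tfrac{1}{2}|v|^{2}+O(|v|^{4}),\qquad|\tr e^{v}|^{2}=N^{2}-N|v|^{2}+O(|v|^{4}).
\]
Laplace's method gives $\beta(1-\pi_{\beta})\rightarrow N$, which proves the
first claim.

A point $g$ is critical for $w$ exactly when $g-g^{*}$ is scalar, that is, when
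its eigenvalues lie in a set $\{z,-\bar{z}\}$. Apart from the identity, this
leaves $-1$ if $N=2$. If $N=3$ it leaves the two other central elements and the
conjugates of $\operatorname{diag}(-1,-1,1)$. At all these points $w<0$, so
$\Delta w>0$ by (\ref{eq:w}). Recall that $\Delta$ is a sum of squares of unit
left invariant vector fields. Hence every $g\neq1$ has a neighbourhood, and such
a field $V$, for which either $|Vw|$ or $V^{2}w$ is bounded below by a positive
constant on that neighbourhood.

Since $V$ has divergence zero, expanding
$\int(V(\phi e^{\beta w/2}))^{2}dg\geq0$ and integrating by parts gives
\[
\int(V\phi)^{2}\rho_{\beta}\,dg\geq\int\phi^{2}\left(\frac{\beta^{2}}{4}(Vw)^{2}+\frac{\beta}{2}V^{2}w\right)\rho_{\beta}\,dg .
\]
If $\phi$ is supported in the neighbourhood and $\beta$ is large, we deduce
\begin{equation}
\int\phi^{2}\rho_{\beta}\,dg\leq\frac{C}{\beta}\int|\nabla\phi|^{2}\rho_{\beta}\,dg.\label{eq:far}
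\end{equation}

Let $O$ be a small ball around the identity. In exponential coordinates, $-w$ is
uniformly convex on $O$, and the metric and Haar measure are comparable to the
Euclidean ones. The Brascamp--Lieb inequality \cite{BL} therefore shows that,
after a constant has been subtracted from a given smooth $f$,
\[
\int_{O}f^{2}\rho_{\beta}\,dg\leq\frac{C}{\beta}\int_{O}|\nabla f|^{2}\rho_{\beta}\,dg .
\]
Choose finitely many smooth functions $\zeta_{k}$, each supported in one of the
above neighbourhoods, with $\sum_{k}\zeta_{k}^{2}\geq1$ outside $O$. Applying
(\ref{eq:far}) to each $\zeta_{k}f$ and adding, we get
\[
\int f^{2}\rho_{\beta}\,dg\leq\frac{C}{\beta}\int|\nabla f|^{2}\rho_{\beta}\,dg+\frac{C}{\beta}\int f^{2}\rho_{\beta}\,dg .
\]
For large $\beta$ the last term is absorbed by the left hand side.
\end{proof}

By the lemma, $\ell^{2}\leq C\beta$ and $\ell^{2}C_{\rho}\leq C$ for large
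$\beta$. On a bounded interval of $\beta$, the density $\rho_{\beta}$ is bounded
above and below, so $C_{\rho}$ is bounded. On such an interval $\|\Pi\|$ is
continuous and less than one, so $\ell$ is bounded too. Theorem \ref{thm:main}
thus gives the first part of Corollary \ref{cor:wilson}.

Let $N\geq5$, and let $g_{0}$ be the central element $e^{2\pi\mathrm{i}/N}$. Then
\[
w(g_{0}e^{v})=\cos\frac{2\pi}{N}\left(N-\frac{|v|^{2}}{2}\right)+O(|v|^{3}),
\]
so $g_{0}$ is a strict local maximum of $w$ which is not global. For small $r$,
take a smooth function $f$ of the distance to $g_{0}$, equal to $1$ on
$B(g_{0},r)$ and supported in $B(g_{0},2r)$. It is central. For some $c>0$ we
have $w\leq w(g_{0})-2c$ on the support of $\nabla f$, while $w\geq w(g_{0})-c$
near $g_{0}$. Hence
\[
\int|\nabla f|^{2}\rho_{\beta}\,dg\leq Ce^{-c\beta}\int f^{2}\rho_{\beta}\,dg .
\]
For large $\beta$ the support of $f$ has mass at most $\frac{1}{2}$, so
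$\Var_{\rho_{\beta}}(f)\geq\frac{1}{2}\int f^{2}\rho_{\beta}\,dg$. The gauge
invariant function $F=f(U_{\partial p})$ has variance $\Var_{\rho_{\beta}}(f)$,
and $\cE(F)=4\int|\nabla f|^{2}\rho_{\beta}\,dg$. This proves the second part of
Corollary \ref{cor:wilson}.

\subsection{Sharpness of the estimate}

Let $\rho=p_{t}$ with $t\leq1$. In the square $\Lambda_{L}$, the sum in
(\ref{eq:vert}) can be restricted to $j\leq k<j+L$, so $\|Z\|\leq L\|P\|$. With
(\ref{eq:var}) and $C_{\rho}\leq t$, this gives (\ref{eq:easy}). Combining it
with Corollary \ref{cor:heat}, we get the lower bound in Theorem
\ref{thm:sharp}. The upper bounds come from test functions.

\subsubsection{Nested Wilson loops}

Let $\psi$ be a central function, and let $\Gamma\subset\Gamma'$ be rectangles
with $|\Gamma|$ and $|\Gamma'|$ plaquettes. Integrate $\psi(U_{\partial\Gamma'})$
against (\ref{eq:mu}) over one boundary edge of $\Gamma'$. The effect is to
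replace $\psi$ by $e^{t\Delta/2}\psi$, and that edge by the other three sides of
its plaquette. Doing so along a whole side removes a row or a column. By
induction,
\begin{equation}
E_{\mu}\left[\psi(U_{\partial\Gamma'})\,\big|\,U_{e},\ e\subset\Gamma\right]=\left(e^{t(|\Gamma'|-|\Gamma|)\Delta/2}\psi\right)(U_{\partial\Gamma}).\label{eq:nested}
\end{equation}
Removing all the rows shows that
$E_{\mu}[\psi(U_{\partial\Gamma})]=\int\psi\,p_{t|\Gamma|}\,dg$.

Let $\chi$ be the real part of a non-trivial irreducible character, so that
$\Delta\chi=-\kappa\chi$ with $\kappa>0$. At the identity $\nabla\chi$ vanishes
and the Hessian of $\chi$ does not. We claim that for $0<s\leq16$
\begin{equation}
\int|\nabla\chi|^{2}p_{s}\,dg\leq Cs,\qquad\Var_{p_{s}}(\chi)\geq cs^{2}.\label{eq:chi}
\end{equation}
The first bound holds because $|\nabla\chi|^{2}$ is smooth and vanishes at the
identity. For the second, let $\xi$ be Brownian motion on $G$. As
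$s\rightarrow0$, the variable $(\chi(\xi_{s})-\chi(1))/s$ converges in law to a
non-zero quadratic form of a standard Gaussian vector. Hence
$\liminf_{s\rightarrow0}s^{-2}\Var_{p_{s}}(\chi)>0$. Since the variance is
continuous and positive for $s>0$, the claim follows.

Put $r=\lfloor\min\{L/4,t^{-1/2}\}\rfloor\geq1$. Choose concentric squares
$\Gamma_{k}\subset\Lambda_{L}$ of side $2k$, for $r<k\leq2r$, and set
\[
F=\sum_{k=r+1}^{2r}\chi(U_{\partial\Gamma_{k}}).
\]
Note that $4r^{2}t\leq t|\Gamma_{k}|\leq16r^{2}t\leq16$. By (\ref{eq:nested})
and (\ref{eq:chi}), for $k\leq k'$,
\[
\Cov_{\mu}\left(\chi(U_{\partial\Gamma_{k}}),\chi(U_{\partial\Gamma_{k'}})\right)\geq e^{-8\kappa}\Var_{p_{t|\Gamma_{k}|}}(\chi)\geq c\,(r^{2}t)^{2}.
\]
Thus $\Var_{\mu}(F)\geq cr^{2}(r^{2}t)^{2}$. The loops $\partial\Gamma_{k}$ have
no edge in common, so
\[
\cE(F)=\sum_{k=r+1}^{2r}8k\int|\nabla\chi|^{2}p_{t|\Gamma_{k}|}\,dg\leq Cr^{2}(r^{2}t).
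\]
It follows that
\[
\lambda^{\inv}(\Lambda_{L})\leq\frac{C}{r^{2}t}\leq C'\left(1+\frac{1}{tL^{2}}\right).
\]

\subsubsection{Groups which are not semisimple}

In this case there is a non-trivial homomorphism
$e^{\mathrm{i}\vartheta}:G\rightarrow U(1)$. The one-form $d\vartheta$ has
constant length $c_{0}>0$. Let $\vartheta_{p}=\vartheta(U_{\partial p})$, with
all plaquettes oriented anticlockwise. By Lemma \ref{lem:gauge}, these angles are
independent, and each is a centred Gaussian variable of variance $c_{0}^{2}t$
taken modulo $2\pi$. The gauge invariant function
\[
F=\sum_{p\subset\Lambda_{L}}\sin\vartheta_{p}
\]
therefore has variance at least $cL^{2}t$. An interior edge $e$ is traversed in
opposite directions by its two plaquettes $p$ and $p'$, so
\[
\int|\nabla_{e}F|^{2}d\mu=c_{0}^{2}\int(\cos\vartheta_{p}-\cos\vartheta_{p'})^{2}d\mu\leq Ct^{2}.
\]
Each of the $4L$ boundary edges contributes at most $c_{0}^{2}$. Hence
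\[
\lambda^{\inv}(\Lambda_{L})\leq C\left(t+\frac{1}{tL}\right).
\]
Letting $L\rightarrow\infty$ gives $\lambda^{\inv}\leq Ct$, which completes the
proof of Theorem \ref{thm:sharp}.

\end{document}
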